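# The higher isoperimetric functions of Out(Fₙ) and Aut(Fₙ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge1$ and $n\ge 2k+1$, the filling function for $k$-cycles in $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ is equivalent to $\exp(x^{1/k})$. In each dimension, this answers a question of Bridson and Vogtmann for all but finitely many ranks. The same method applies to automorphism groups of free products of finite groups and to loop braid groups. We also answer a question of Ruane: the outer automorphism group of the universal Coxeter group $W_n$ is CAT(0) if and only if $n\le3$.

## 1. Introduction

Let $\Gamma$ act properly and cocompactly on a contractible simplicial complex $X$. The *mass* $|c|$ of an integral chain is its $\ell^1$-norm. The $k$-dimensional isoperimetric function of $\Gamma$ is
$$\mathrm{FV}^{k+1}_\Gamma(x)=\sup_{z\in Z_k(X),\ |z|\le x}\ \min\{|c| : \partial c=z\}.$$
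Write $f\preceq g$ if $f(x)\le Cg(Cx+C)+Cx+C$ for some $C$, and $f\simeq g$ if $f\preceq g\preceq f$. Up to $\simeq$, this function is a quasi-isometry invariant. So is the function $\delta^k$ that measures fillings of $k$-spheres by balls [AWP, Y]. The function $\delta^1$ is the Dehn function. One has $\delta^2\preceq \mathrm{FV}^3$, and $\delta^k\simeq\mathrm{FV}^{k+1}$ for $k\ge3$ (see [ABDY]).

### Previous results

Bridson and Vogtmann asked for the higher-dimensional isoperimetric functions of $\mathrm{GL}_n(\mathbb Z)$, $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ [BV2, Question 36].

- For $\mathrm{GL}_n(\mathbb Z)$, Leuzinger and Young [LY] proved that the answer is $x^{(k+1)/k}$ once $n\ge k+3$.
- For $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$, Hatcher and Vogtmann [HV] proved an exponential upper bound in every dimension.
- For $k=1$ and $n\ge 3$ that bound is sharp, by Bridson–Vogtmann [BV1, BV3] and Handel–Mosher [HM].

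For $k\ge2$, I know of no earlier superpolynomial lower bound or subexponential upper bound for these two families.

### New results

**Theorem A.** *Let $\Gamma$ be $\mathrm{Out}(F_n)$ or $\mathrm{Aut}(F_n)$, and let $k\ge1$. Then $\mathrm{FV}^{k+1}_\Gamma(x)\preceq\exp(x^{1/k})$ for every $n$, and*
$$\mathrm{FV}^{k+1}_\Gamma(x)\simeq\exp(x^{1/k})\qquad\text{for } n\ge2k+1.$$

Consequently $\delta^k\simeq\exp(x^{1/k})$ when $k\ge3$ and $n\ge 2k+1$.

Let $P\Sigma\mathrm{Aut}_n$ be the group of automorphisms of $F_n$ that send each basis element to a conjugate of itself. It is known as the McCool group, or pure loop braid group. Let $P\Sigma\mathrm{Out}_n$ be its image in $\mathrm{Out}(F_n)$.

**Theorem B.** *Let $G$ be a free product of $n$ nontrivial finite groups, and let $k\ge1$. Then $\mathrm{FV}^{k+1}(x)\simeq\exp(x^{1/k})$*

- *for $\mathrm{Aut}(G)$ and $P\Sigma\mathrm{Aut}_n$ when $n\ge3k+1$;*
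- *for $\mathrm{Out}(G)$ and $P\Sigma\mathrm{Out}_n$ when $n\ge3k+2$.*

*The Dehn functions of these groups are exponential for $n\ge4$ and $n\ge5$ respectively. In those ranges the groups are therefore neither automatic nor CAT(0).*

Let $W_n$ be the free product of $n$ groups of order two. Ruane asked whether $\mathrm{Out}(W_n)$ is a CAT(0) group for $n\ge4$ [L1, Question 2]. Cunningham [C] and Lyman [L2] ruled out equivariant piecewise Euclidean or piecewise hyperbolic CAT(0) metrics on two particular complexes. Koban and Piggott [KP] asked the corresponding question for a class of groups containing $P\Sigma\mathrm{Aut}_n$, $n\ge3$.

**Theorem C.** *Each of $\mathrm{Out}(W_n)$, $\mathrm{Aut}(W_n)$ and $P\Sigma\mathrm{Out}_n$ is a CAT(0) group if and only if $n\le3$. The group $P\Sigma\mathrm{Aut}_n$ is a CAT(0) group if and only if $n\le2$.*

Theorem A gives only an upper bound when $n\le2k$. It also gives only an upper bound for $\delta^2$, because our hard 2-cycles are tori rather than spheres.

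### Method

The key idea of [BV3] is to place the spine of Outer space between two simplicial maps. The first attaches extra edges to a smaller graph, and the second restricts a tree to a subgroup. We restrict to $k$ free factors at once, and we record two marked points in each minimal subtree. (Marked points also appear in the retractions of [HM].) The composite then becomes the identity on a complex that maps to a product of $k$ trees. There, a product of $k$ loops is hard to fill. Products of hard loops were used for a related purpose by Young [Y].

The upper bound has two ingredients. One is a quantitative combinatorial version of the folding contraction of Skora and Guirardel–Levitt [GL]. The other is a discrete version of Papasoglu's proof [P] of the Gromov–Guth filling radius and width inequalities.

## 2. Spaces of trees

Write $G=A_1*\dots*A_n$. We treat three cases together.

- **(F)** Each $A_i=\langle x_i\rangle$ is infinite cyclic, $n\ge2$, and the groups are $\mathrm{Aut}(G)$ and $\mathrm{Out}(G)$.
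- **(P)** Each $A_i$ is finite and nontrivial, $n\ge3$, and the groups are $\mathrm{Aut}(G)$ and $\mathrm{Out}(G)$.
- **(S)** $G$ is as in (F), and the groups are $P\Sigma\mathrm{Aut}_n$ and $P\Sigma\mathrm{Out}_n$.

A *$G$-tree* is a simplicial tree with a cocompact $G$-action without inversions, with trivial edge stabilizers and finite vertex stabilizers. In case (S) we also require that the axes of distinct conjugates of the subgroups $A_1,\dots,A_n$ have no common edge. Edges have length one.

A $G$-tree may carry finitely many marked vertices. A vertex is *redundant* if it has valence two, has trivial stabilizer, and is not in the orbit of a marked vertex. To *reduce* a tree, pass to the smallest nonempty invariant subtree containing the marked vertices, and erase the redundant vertices.

A *collapse* $\kappa\colon T\to T'$ between $G$-trees contracts an invariant set of edges and respects the marked vertices. We then write $T'\le T$. This relation is preserved by reduction.

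A collapse sends geodesics onto geodesics and respects the identifications $\partial T=\partial G=\partial T'$. Hence:

> **(∗)** Collapses commute with taking medians of ends, minimal subtrees of infinite finitely generated subgroups, and fixed vertices of nontrivial finite subgroups. They also commute with nearest-point projections of vertices or ends to these subtrees.

Let $K=K(G)$ be the poset of equivariant isomorphism classes of reduced $G$-trees. Let $L=L(G)$ be the analogous poset of trees with one marked vertex $*$, which may have valence one. We identify posets with their order complexes, so order-preserving maps are simplicial. In case (F), $K$ is the spine of Outer space.

An automorphism $\psi$ acts on trees by letting $g$ act as $\psi^{-1}(g)$. The resulting actions of our automorphism group on $L$, and of our outer automorphism group on $K$, are proper and cocompact, for the standard reasons:

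- There are finitely many quotient graphs of groups, each with finitely many symmetries and collapses.
- In case (S) one also records the $n$ oriented circuits representing the $x_i$. Together they cross each edge at most once, so there are again finitely many possibilities.

Forgetting $*$ and reducing gives a simplicial map $L\to K$. Marking the median of three fixed ends of $G$ gives a section, which is simplicial by (∗). Thus **$K$ is a simplicial retract of $L$**. Simplicial maps do not increase mass or area. So upper bounds for filling pass from $L$ to $K$, and lower bounds pass from $K$ to $L$.

Both complexes are contractible. This follows from Proposition 4.1, whose proof is independent of Section 3.

## 3. The lower bound

### 3.1. The building block

Let $H$ be $F_2$, or a free product $A*B*C$ of three nontrivial finite groups. A reduced $H$-tree has two or three edge orbits. So $K(H)$ is one-dimensional and contractible, that is, a tree.

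**Lemma 3.1.** *There are $\varphi\in\mathrm{Aut}(H)$, $h\in H$ and $\lambda>1$ such that, in any fixed $H$-tree, $\varphi^{N}(h)$ and $\varphi^{-N}(h)$ have translation length at least $c\lambda^N$ for some $c>0$.*

*Proof.* All $H$-trees are equivariantly quasi-isometric, so it suffices to check one. For $F_2$, take $h$ to be a basis element and let $\varphi$ induce a hyperbolic matrix on $\mathbb Z^2$.

For $A*B*C$, choose nontrivial elements $a,b,c$ of the three factors. Let $\alpha_1$ conjugate $A$ by $b$, let $\alpha_2$ conjugate $B$ by $c$, and let $\alpha_3$ conjugate $C$ by $a$. Each fixes the other two factors. Put $\varphi=\alpha_1\alpha_2\alpha_3$ and $h=ab$.

Use the tree whose quotient is a tripod with leaf groups $A,B,C$. For an automorphism $\psi$, consider the triangle formed by the vertices $v_A,v_B,v_C$ fixed by $\psi(A),\psi(B),\psi(C)$.

Replacing $\psi$ by $\psi\alpha_i^{\pm1}$ moves one of these vertices by a nontrivial element fixing another, which we call the pivot. Suppose the pivot does not lie between the other two vertices before the move. Then it does afterwards, because edge stabilizers are trivial. The two sides at the pivot keep their lengths, and the length of the third side becomes their sum.

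As we spell out $\varphi^{\pm N}$, the pivots rotate cyclically. The supposition holds at the first move. It holds at each later move because the previous pivot is then the middle vertex. So all three side lengths grow by a Fibonacci recursion. Finally, $\psi(ab)$ has translation length $2d(v_A,v_B)$. ∎

Let $Y$ be the poset of reduced triples $(S,p,q)$, where $S$ is a *minimal* $H$-tree and $p,q$ are marked vertices. Forgetting $p,q$ gives a simplicial map $\beta\colon Y\to K(H)$. Its vertex fibres are connected, by sliding the marked points, and every edge lifts. So $Y$ is connected.

The group $(H\times H)\rtimes\langle\varphi\rangle$ acts on $Y$, with $(g,g')(S,p,q)=(S,gp,g'q)$. The map $\beta$ is equivariant, where $H\times H$ acts trivially on $K(H)$.

Let $\Lambda$ be the subgroup generated by $\varphi$, $s=(h,1)$ and $s'=(1,h)$. Fix $y_0\in Y$ and edge paths from $y_0$ to $\varphi y_0$, $sy_0$ and $s'y_0$. Call the first path $\eta$. These paths define an equivariant map from the Cayley graph of $\Lambda$ to $Y$. The relation
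$$w_N=[\varphi^Ns\varphi^{-N},\ \varphi^{-N}s'\varphi^N]$$
therefore gives a loop $\ell_N$ in $Y$ of length $O(N)$. This is essentially the word used in [BV1, BV3].

### 3.2. Products of these loops are hard to fill

Take $k$ building blocks $H_i,Y_i,\Lambda_i,\dots$. The order complex of $\mathbf Y=\prod Y_i$ is the standard triangulation of the product. Let $z_N$ be the product of the $k$ loops $\ell_N$. It is a $k$-cycle of mass $O(N^k)$.

**Proposition 3.2.** *There are $c_0>0$ and $\lambda>1$ such that, for large $N$, every chain $c$ in $\mathbf Y$ with $\partial c=z_N$ has $|c|\ge c_0\lambda^N$.*

*Proof.* **The part of $z_N$ over one simplex.** First consider one factor. Put
$$u=(\varphi^N(h),1),\qquad v=(1,\varphi^{-N}(h)),\qquad \pi_N=\sum_{j=-N}^{N-1}\varphi^j\eta.$$
As a chain, $\ell_N$ is $(1-u)(1-v)\pi_N$ plus four paths. The $\beta$-images of these four paths lie within bounded distance of $\varphi^{\pm N}\beta(y_0)$.

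The class of $\varphi$ has infinite order in $\mathrm{Out}(H)$, so it translates along an axis in the tree $K(H)$. Fix an edge $\varepsilon$ of this axis. Only finitely many of the paths $\varphi^j\eta$ have an edge mapping onto $\varepsilon$. For large $N$, the path $\beta(\pi_N)$ crosses $\varepsilon$ algebraically once. So for large $N$ the part of $\ell_N$ over $\varepsilon$ is $(1-u)(1-v)\mu_0$, where the chain $\mu_0$ is independent of $N$ and $\beta_*\mu_0=\pm\varepsilon$.

Now consider $\beta\colon\mathbf Y\to\prod K(H_i)$. Its target has dimension $k$. Fix a $k$-simplex $\sigma$ in the cube $\varepsilon_1\times\dots\times\varepsilon_k$. Say that a simplex is *over $\sigma$* if it maps onto $\sigma$. The part of $z_N$ over $\sigma$ is
$$\prod_{i=1}^k(1-u_i)(1-v_i)\,\mu,\tag{1}$$
where $\mu$ is independent of $N$ and $\beta_*\mu=\pm\sigma$.

**Heights.** Let $(S_1,\dots,S_k)$ be the least vertex of $\sigma$, and fix a root vertex in each $S_i$. The least vertex of a $k$-simplex $\tau$ over $\sigma$ specifies points $p_i,q_i$ in a subdivision of $S_i$. Each of these $2k$ points has a *carrier*, the smallest closed cell of $S_i$ containing it. Define the *height* of $\tau$ to be the largest of the $2k$ distances from a carrier to its root.

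Suppose a $(k+1)$-simplex $\Delta$ has a face over $\sigma$. Since $\sigma$ is maximal, $\Delta$ maps onto $\sigma$, and exactly two consecutive vertices of $\Delta$ are identified. So $\Delta$ has exactly two $k$-faces over $\sigma$, and they occur in $\partial\Delta$ with opposite signs.

The least vertices of these two faces are equal or comparable. By (∗), a collapse between two subdivisions of $S_i$ preserves every closed cell of $S_i$. Hence the heights of the two faces differ by at most one.

For an integer $r$, let $a_r$ be the cochain equal to $1$ on the $k$-simplices over $\sigma$ of height at most $r$, oriented by the order, and equal to $0$ elsewhere. We have shown that $\sum_r|a_r(\partial\Delta)|\le1$ for every $(k+1)$-simplex $\Delta$. Therefore
$$|c|\ge\sum_r|a_r(z_N)|.$$

Expand (1). The term $\mu$ has bounded heights. In every other term some marked point has been moved by $\varphi_i^{\pm N}(h_i)$. By Lemma 3.1, all heights in those terms exceed $c_1\lambda^N$ for large $N$, where $c_1>0$. So $a_r(z_N)=\pm1$ for all $r$ between a constant and $c_1\lambda^N$. ∎

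### 3.3. The retraction

**Proposition 3.3.** *For suitable building blocks there are simplicial maps $\mathbf Y\xrightarrow{\iota}X\xrightarrow{\rho}\mathbf Y$ with $\rho\iota=\mathrm{id}$ in each of these situations:*

1. *case (F), $X=K$, $n\ge2k+1$;*
2. *case (P), $X=K$, $n\ge3k+2$;*
3. *case (P), $X=L$, $n\ge3k+1$.*

*Proof.* Let $y=(S_i,p_i,q_i)_{i=1}^k$. We build $\iota(y)$ by adding free orbits of edges to the forest $\bigsqcup_i G\times_{H_i}S_i$. We also specify two *anchors* $\xi^\pm$, defined in every tree of $X$.

In (1), write $G=H_1*\dots*H_k*\langle t\rangle*F'$ with $H_i\cong F_2$. Add the edges $[q_i,p_{i+1}]$ for $i<k$, the edge $[q_k,tp_1]$, and an edge $[p_1,t'p_1]$ for each basis element $t'$ of $F'$. The anchors are the ends $\xi^\pm=t^{\pm\infty}$.

In (2) and (3), write $G=H_0*H_1*\dots*H_{k+1}$, where:

- $H_0=A_1$ in (2), and $H_0=1$ in (3);
- each of $H_1,\dots,H_k$ is the free product of three of the $A_j$;
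- $H_{k+1}$ is the free product of the remaining factors, which include $A_n$.

Let $S_0$ be a point $q_0$. In (3) it is the marked vertex. Fix a reduced $H_{k+1}$-tree $S_{k+1}$, a point if $H_{k+1}$ is finite, and let $p_{k+1}$ be its vertex fixed by $A_n$. Add the edges $[q_i,p_{i+1}]$ for $0\le i\le k$. The anchor $\xi^+$ is the vertex fixed by $A_n$. The anchor $\xi^-$ is the vertex fixed by $A_1$ in (2), and is $*$ in (3).

In each case $\iota(y)$ is a reduced $G$-tree by Bass–Serre theory, and $\iota$ preserves order. The minimal $H_i$-subtree of $\iota(y)$ is $S_i$. The geodesic from $\xi^-$ to $\xi^+$ enters it at $p_i$ and leaves it at $q_i$. In particular, in (1) neither anchor is an end of $H_i$.

For any $T\in X$, let $\rho_i(T)$ be the minimal $H_i$-subtree of $T$, marked by the projections of $\xi^-$ and $\xi^+$, and then reduced. By (∗), the map $\rho=(\rho_1,\dots,\rho_k)$ preserves order. By the previous paragraph, $\rho\iota=\mathrm{id}$. ∎

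The cycle $\iota_*z_N$ has mass $O(N^k)$. If $c$ fills it, then $\rho_*c$ fills $z_N$, so $|c|\ge c_0\lambda^N$. This proves $\mathrm{FV}^{k+1}(x)\succeq\exp(x^{1/k})$ in cases (F) and (P). For $k=1$ the cycles are loops, so the Dehn function is at least exponential.

### 3.4. Case (S)

Apply (2) or (3) to $G=W_n$. Let $(H_i\times H_i)\rtimes\langle\varphi_i\rangle$ act on $G$ as follows, fixing all factors not mentioned:

- $\varphi_i$ acts on $H_i$;
- $(g,1)$ acts by $x\mapsto gxg^{-1}$ on $H_j$ for $j\ge i$;
- $(1,g)$ acts by $x\mapsto g^{-1}xg$ on $H_j$ for $j>i$.

The actions for different $i$ commute. Indeed, the $i$-th group preserves $H_0*\dots*H_i$ and acts on $H_{i+1}*\dots*H_{k+1}$ by conjugation by elements of $H_i$. The later groups act by automorphisms of $H_{i+1}*\dots*H_{k+1}$ and fix $H_0*\dots*H_i$.

On $\iota(y)$, these three types of automorphism respectively twist $S_i$ by $\varphi_i$, move $p_i$ to $gp_i$, and move $q_i$ to $gq_i$. So $\iota$ is $\prod\Lambda_i$-equivariant.

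The formulas for $\varphi_i$, for $h_i$, and for these actions also make sense in $F_n$. They define groups $\tilde\Lambda_i\to\Lambda_i$, in which $w_N$ is still a relation. They also define a homomorphism $\tilde\Lambda=\prod\tilde\Lambda_i\to P\Sigma\mathrm{Aut}_n$, compatible with the natural map $P\Sigma\mathrm{Aut}_n\to\mathrm{Aut}(W_n)$.

Let $Q$ be the product of the Cayley graphs of the $\tilde\Lambda_i$. Let $\zeta_N\in Z_k(Q)$ be the product of the loops $w_N$. Our construction gives a $\tilde\Lambda$-equivariant chain map $\theta\colon C_*(Q)\to C_*(X)$ with $\theta\zeta_N=\iota_*z_N$.

Let $\tilde X$ be the complex of case (S) corresponding to $X$. The groups $P\Sigma\mathrm{Aut}_n$ and $P\Sigma\mathrm{Out}_n$ act trivially on $H_1(F_n)$, so they are torsion-free by the Baumslag–Taylor theorem. The relevant one therefore acts freely on $\tilde X$.

Since $X$ and $\tilde X$ are acyclic, there are equivariant augmentation-preserving chain maps
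$$C_*(Q)\xrightarrow{\ \tilde\theta\ }C_*(\tilde X)\xrightarrow{\ \pi\ }C_*(X)$$
and an equivariant chain homotopy $D$ with $\pi\tilde\theta-\theta=\partial D+D\partial$. There are finitely many orbits of cells, so each of these maps increases mass by at most a constant factor.

The cycle $\tilde\theta\zeta_N$ has mass $O(N^k)$. If $c$ fills it, then $\pi c-D\zeta_N$ fills $\iota_*z_N$. Hence $|c|\ge c_2\lambda^N-O(N^k)$ with $c_2>0$. For $k=1$ we choose $\tilde\theta$ to send edges to edge paths, so that the cycles are loops.

This proves all the lower bounds in Theorems A and B.

## 4. The upper bound

We work in $L$ and treat the three cases together. Chains are oriented simplicial chains, so a simplex with a repeated vertex is zero.

Let $\mathcal S$ be $\{x_1,\dots,x_n\}$ in cases (F) and (S), and $\bigcup_i(A_i\setminus1)$ in case (P). For $T\in L$ put
$$\|T\|=\max_{s\in\mathcal S}d_T(*,s*).$$

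### 4.1. A controlled contraction

**Proposition 4.1.** *Let $Z\subset L$ be a finite subposet. There is a finite sequence of order-preserving maps $\Psi_i\colon Z\to L$, starting with a constant map and ending with the inclusion, such that:*

1. *for each $i$, either $\Psi_i\le\Psi_{i+1}$ on all of $Z$, or $\Psi_i\ge\Psi_{i+1}$ on all of $Z$;*
2. *for each $T$, we have $\Psi_i(T)\ne\Psi_{i+1}(T)$ for at most $2n\|T\|+1$ values of $i$;*
3. *$\|\Psi_i(T)\|\le3\|T\|$ for all $i$ and $T$.*

*Proof.* We fold a fixed tree onto each $T\in Z$, using the same schedule of folds for every $T$.

**The initial tree.** Let $U\in L$ have marked vertex $o$, with trivial stabilizer, and further vertices $o_1,\dots,o_n$. Its edge orbits are represented by the edges $[o,o_i]$ and, when $A_i$ is infinite, the edges $[o_i,x_io_i]$. When $A_i$ is finite, it is the stabilizer of $o_i$.

For $T\in Z$, define an equivariant map $f_T$ on the vertices of $U$. It sends $o$ to $*$, and sends $o_i$ to the projection of $*$ to the axis or fixed vertex of $A_i$. For an edge $E$ of $U$, let $f_T(E)$ be the geodesic between the images of its endpoints.

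For an edge $e$ of $T$, put
$$P_e=\{E : e\subset f_T(E)\}.$$
This set is finite, because $e$ has trivial stabilizer and $U$ has finitely many edge orbits. It is nonempty because $T$ is reduced. By (∗), it is unchanged by a collapse in which $e$ survives.

The set $P_e$ determines the partition of the vertices of $U$ according to the side of $e$ to which they map. Indeed, two vertices map to the same side exactly when an even number of edges of $P_e$ separate them.

*Distinct edges $e,e'$ of $T$ have $P_e\ne P_{e'}$.* Suppose otherwise. Both sides of every edge contain image vertices, so the middle component of $T\setminus(e\cup e')$ would contain no image vertex. For the same reason it could not branch. But the orbit of $*$ and all vertices with nontrivial stabilizer are image vertices. So the middle component would contain a redundant vertex, a contradiction.

Form $T^0$ from $U$ by replacing each edge $E$ by a copy of the path $f_T(E)$, which may be a point. The edges of $T^0$ are the pairs $(E,e)$ with $E\in P_e$. They form at most $n\|T\|$ orbits. There is an equivariant map $T^0\to T$ sending $(E,e)$ to $e$. It is injective on $[o,so]$ for each $s\in\mathcal S$, and on the axis of each $x_i$.

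**The schedule.** A *label* is a triple $(E,E',P)$, where $P=P_e$ for some edge $e$ of some tree in $Z$, and $E,E'$ are distinct elements of $P$. There are finitely many $G$-orbits of labels.

Choose one pair $(E,E')$ from each orbit of pairs that occurs. List these pairs so that the length of the segment of $U$ they span is nondecreasing.

For a fixed pair, let $w$ be the endpoint of $E$ nearer to $E'$. Let $W(P)$ be the part containing $w$ in the partition determined by $P$. List the finitely many labels with this pair in an order extending inclusion of the sets $W(P)$.

This gives a finite list of orbit representatives of labels. Suppose the $j$-th is $(E,E',P)$. If $T$ has an edge $e$ with $P_e=P$, form $T^j$ from $T^{j-1}$ by identifying the images of $(E,e)$ and $(E',e)$, equivariantly and compatibly with the map to $T$. Otherwise put $T^j=T^{j-1}$.

**Claim.** *The two edges to be identified are already equal, or share a vertex, in $T^{j-1}$.*

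Let $\gamma$ be the path in $T^0$ strictly between $(E,e)$ and $(E',e)$. Suppose first that $\gamma$ contains an edge $(E'',e)$. Then $E''$ lies strictly between $E$ and $E'$. The orbits of the labels $(E,E'',P)$ and $(E'',E',P)$ came earlier, so the two edges are already equal.

Otherwise the image of $\gamma$ in $T$ avoids $e$ and has both endpoints on $e$, so it is a closed path. It therefore reduces to a point by successive cancellations of adjacent inverse edges. Each cancellation pairs two edges $(E_1,e_1)$ and $(E_2,e_1)$ of $\gamma$, with $E_1\ne E_2$. There are two possibilities.

- If $\{E_1,E_2\}\ne\{E,E'\}$, this pair spans a shorter segment, so its label came earlier.
- If $\{E_1,E_2\}=\{E,E'\}$, then $e_1$ lies between $f_T(w)$ and $e$. Hence $W(P_{e_1})\subsetneq W(P_e)$, and again the label came earlier.

So the same cancellations can be made in $T^{j-1}$. The image of $\gamma$ there is closed, which proves the claim.

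Thus each nontrivial step is an equivariant Stallings fold, and by induction each $T^j$ is a tree. The two folded edges lie in different orbits, since $e$ has trivial stabilizer. So each fold lowers the number of edge orbits, and at most $n\|T\|$ steps are nontrivial for $T$. After the last step the map to $T$ is bijective on edges, so it is an isomorphism.

**Half-folds.** For a nontrivial step, define $T^{j-1/2}$ by subdividing the two edge orbits at their midpoints and folding only the halves at the common vertex. This replaces the two edges by a tripod. Collapsing the orbit of its stem gives $T^{j-1}$. Collapsing the orbits of its two prongs gives $T^j$. For a trivial step, put $T^{j-1/2}=T^j$. Mark the image of $o$ in each tree. After reduction we have
$$U\ge T^0\le T^{1/2}\ge T^1\le T^{3/2}\ge\cdots\ge T.\tag{2}$$

Before reduction, each $T^t$ maps equivariantly to $T$ without contracting any edge. So it has trivial edge stabilizers and finite vertex stabilizers.

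The map $T^t\to T$ is injective on each $[o,so]$, and on the axis of each $x_i$, because $T^0\to T$ is. The first property gives $\|T^t\|\le2\|T\|$, where the factor 2 allows for half-edges. The second shows that $T^t$ satisfies the axis condition in case (S). Also $\|U\|\le3$.

Let $\Psi_0(T),\Psi_1(T),\dots$ be the terms of (2). Properties 1–3 have now been verified.

**The maps preserve order.** Let $\kappa\colon T\to T'$ be a collapse in $Z$. We show that $(T')^t$ is obtained from $T^t$ by contracting all edges lying over edges contracted by $\kappa$. For $t=0$ this follows from (∗). Consider the next step, with label $(E,E',P)$.

- If $T$ has no edge $e$ with $P_e=P$, then neither does $T'$. Nothing happens in either tree.
- If $e$ exists and survives, the same pair of edges is half-folded and then folded in both trees, unless it is already identified in both.
- If $e$ is contracted, nothing happens for $T'$, by injectivity of $e\mapsto P_e$. The step for $T$ alters only adjacent edges lying over $e$ and their translates, all of which are contracted.

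In each case the assertion persists. ∎

Comparable order-preserving maps are homotopic, so every finite subcomplex of $L$ is null-homotopic in $L$. Hence $L$ is contractible.

**Corollary 4.2.** *Let $z$ be a reduced $r$-cycle in $L$ whose vertices have norm at most $M$. Then $z$ bounds a chain of mass at most $(r+1)^2(2nM+1)|z|$ whose vertices have norm at most $3M$.*

*Proof.* For order-preserving maps $\Psi\le\Psi'$, use the prism operator
$$[T_0<\dots<T_r]\mapsto\sum_j(-1)^j[\Psi T_0,\dots,\Psi T_j,\Psi'T_j,\dots,\Psi'T_r].$$
It vanishes on any simplex on which the two maps agree. Sum these operators, with the appropriate signs, along the sequence of Proposition 4.1. Each simplex contributes at no more than $(r+1)(2nM+1)$ steps. ∎

For an edge loop, the same prisms form a null-homotopy, with the same bound on the number of nondegenerate triangles.

Let $\Gamma$ be the group acting on $L$, and let $d$ be the edge-path metric on $L$. For each vertex $v$, choose $\gamma_v\in\Gamma$ such that $\gamma_v^{-1}v$ lies in a fixed finite set. Put $\|T\|_v=\|\gamma_v^{-1}T\|$.

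A fixed automorphism changes norms by a bounded factor. For adjacent $v,w$, the element $\gamma_w^{-1}\gamma_v$ lies in a fixed finite set. So there is a constant $C$ with
$$\|v\|_v\le C,\qquad\|T\|_w\le C^{d(v,w)}\|T\|_v.\tag{3}$$
Corollary 4.2 holds for each norm $\|\cdot\|_v$, by translation.

A loop of length $x$ through $v$ has vertices of $v$-norm at most $C^{x+1}$. Therefore **the Dehn function is at most exponential**.

### 4.2. Straightening large simplices

Let $\mathcal D\supset L$ be the simplicial complex whose simplices are all finite sets of vertices of $L$. Diameters are measured with $d$.

**Lemma 4.3.** *There is a chain map $\mathrm{st}\colon C_*(\mathcal D)\to C_*(L)$, equal to the identity on $C_*(L)$, and there are constants $C_j$, such that $|\mathrm{st}(\tau)|\le e^{C_jR}$ for every $j$-simplex $\tau$ of diameter at most $R$, where $R\ge1$.*

*Proof.* We induct on $j$. We also require that $\|T\|_v\le e^{C_jR}$ for every $v\in\tau$ and every vertex $T$ of $\mathrm{st}(\tau)$.

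If $\tau$ is a simplex of $L$, put $\mathrm{st}(\tau)=\tau$. The bounds follow from (3).

Otherwise choose $v\in\tau$. By induction and (3), the reduced cycle $\mathrm{st}(\partial\tau)$ has mass $e^{O(R)}$, and its vertices have $v$-norm $e^{O(R)}$. Let $\mathrm{st}(\tau)$ be the filling given by Corollary 4.2 for the norm $\|\cdot\|_v$. Its mass and the $v$-norms of its vertices are $e^{O(R)}$. Inequality (3) gives the bound for the other vertices of $\tau$. ∎

### 4.3. A discrete filling radius inequality

**Lemma 4.4.** *Let $z$ be a $k$-cycle in $L$ of mass $V\ge1$, and put $R=\lfloor kV^{1/k}\rfloor+1$. Then $z$ bounds a chain in $\mathcal D$ of mass at most $(k+1)(k+1)!\,V$, all of whose simplices have diameter at most $2R$.*

*Proof.* Call a set of $k$-simplices *small* if each connected component of its union has all its vertices in some ball of radius $R$. Let $Z_0$ be the set of $k$-simplices occurring in $z$. For $j=1,\dots,k$, choose $Z_j\subset Z_{j-1}$ of least cardinality such that $Z_{j-1}\setminus Z_j$ is small.

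Fix a vertex $x$. Let $m_j(r)$ be the number of simplices of $Z_j$ with all vertices in the closed ball $B(x,r)$.

For $r\le R$, modify $Z_j$ as follows. Remove its simplices contained in $B(x,r)$. Add all simplices of $Z_{j-1}$ that are contained in $B(x,r+1)$ but not in $B(x,r)$. The new complement in $Z_{j-1}$ consists of simplices inside $B(x,r)$, together with simplices of $Z_{j-1}\setminus Z_j$ disjoint from that ball. So it is still small. Minimality of $Z_j$ gives
$$m_j(r)\le m_{j-1}(r+1)-m_{j-1}(r)\qquad(0\le r\le R).$$

Suppose $Z_k\neq\emptyset$, and take $x$ to be a vertex of one of its simplices. Then $m_k(r)\ge1$ for $r\ge1$. Summing repeatedly gives $m_{k-i}(r)\ge\binom{r-1}{i}$ for $1\le r\le R+1$. Hence
$$V\ge m_0(R+1)\ge\binom Rk\ge(R/k)^k>V,$$
a contradiction. So $Z_0$ is the union of the $k$ small sets $Z_{j-1}\setminus Z_j$.

For each component of each of these sets, fix the centre of an $R$-ball containing it. For each face $\tau$ of a simplex of $Z_0$, choose one such component containing $\tau$, and let $\pi(\tau)$ be its centre. Also choose a vertex $\nu(\tau)$ of $\tau$. Both $\pi$ and $\nu$ define simplicial maps from the barycentric subdivision of the support of $z$ to $\mathcal D$.

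The map $\nu$ is a simplicial approximation to the identity, so $\nu_*(\mathrm{sd}\,z)=z$.

Consider a flag $\tau_0\subset\dots\subset\tau_k$. All $k+1$ chosen components contain the vertex $\tau_0$, and that vertex lies in at most $k$ components. So two of the $\pi(\tau_i)$ coincide, and $\pi_*(\mathrm{sd}\,z)=0$.

The prism between $\pi$ and $\nu$ therefore fills $z$, with the stated mass. For each flag, all the vertices $\nu(\tau_i)$ and $\pi(\tau_i)$ lie within $R$ of $\tau_0$. This gives the diameter bound. ∎

Apply $\mathrm{st}$ to the chain of Lemma 4.4. The result fills $z$ in $L$ and has mass at most
$$(k+1)(k+1)!\,V\,e^{2C_{k+1}R}\le\exp(C'V^{1/k}).$$
The same bound holds in the retract $K$. Together with Section 3, this proves Theorems A and B. ∎

## 5. Proof of Theorem C

The positive cases are known. The group $\mathrm{Aut}(W_3)\cong\mathrm{Aut}(F_2)$ is CAT(0) by [PRW], and the other groups in the stated ranges are virtually free.

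CAT(0) groups have at most quadratic Dehn function. So Theorem B leaves only
$$\mathrm{Out}(W_4),\qquad P\Sigma\mathrm{Aut}_3,\qquad P\Sigma\mathrm{Out}_4.$$
We exclude these by an angle computation, in the spirit of Gersten's translation length argument [G].

All three groups have rational cohomological dimension at most two. For $\mathrm{Out}(W_4)$, a reduced $W_4$-tree has between three and five edge orbits, so $\dim K=2$. For the other two, see [Co, MM].

Suppose that one of these groups, $\Gamma$, acts properly and cocompactly by isometries on a proper CAT(0) space $X$. A quasi-isometric embedding $\mathbb Z^3\to\Gamma$ would force $\mathrm{cd}_{\mathbb Q}\Gamma\ge3$ [S]. So $X$ contains no flat $\mathbb R^3$.

We use the following standard facts [BH, II.6–7]. An element $g$ of infinite order is hyperbolic, with translation length $|g|>0$, and $\mathrm{Min}(g)=X_g\times\mathbb R$. Its centralizer $C(g)$ preserves this splitting and acts on $\mathbb R$ by translations.

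For $a\in C(g)$, let $\langle g,a\rangle$ be $|g|$ times the signed translation of $a$ along $\mathbb R$, in the direction of $g$. This is a homomorphism in $a$, and it is invariant under simultaneous conjugation. If $a$ also has infinite order, it is the inner product of the translation vectors of $g$ and $a$ on a common invariant flat. In particular it is then symmetric, and it defines an angle $\angle(g,a)$.

**Lemma 5.1.** *Let $g_1,\dots,g_m\in\Gamma$, with indices mod $m$. Suppose that $g_i$ and $g_{i+1}$ generate $\mathbb Z^2$, and that no nontrivial powers of $g_{i-1}$ and $g_{i+1}$ commute. Then $\sum_i\angle(g_i,g_{i+1})\ge2\pi$.*

*Proof.* The boundary $\partial X$ with the angular metric is CAT(1) [BH, II.9]. The attracting endpoints of $g_i$ and $g_{i+1}$ are joined in it by a unique geodesic, of length $\angle(g_i,g_{i+1})\in(0,\pi)$. A closed local geodesic in a CAT(1) space has length at least $2\pi$. So it suffices to show that consecutive arcs join to form a local geodesic.

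Write $a,g,b$ for $g_{i-1},g_i,g_{i+1}$. The centralizer $C(g)$ acts cocompactly on $\mathrm{Min}(g)$ [R], and hence on $X_g$. Since $X$ has no flat $\mathbb R^3$, the space $X_g$ has no flat plane. By the Flat Plane Theorem it is Gromov hyperbolic, and any two distinct boundary points are joined by a line [BH, III.H.1].

Both $a$ and $b$ act hyperbolically on $X_g$. Suppose they have the same attracting endpoint there. Then there are integers $p_j,q_j\to\infty$ and $r_j$ such that the elements $b^{-q_j}a^{p_j}g^{r_j}$ move a fixed point of $X$ a bounded distance. By properness, infinitely many of these elements coincide. This gives $b^q=a^pg^r$ with $q\neq0$. So $b^q$ commutes with $a$, contrary to hypothesis.

The two endpoints are therefore joined by a line $l\subset X_g$. The boundary circle of the flat plane $l\times\mathbb R$ contains both arcs, on opposite sides of the attracting endpoint of $g$. ∎

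For $w$ in the subgroup generated by the generators other than $x_j$, let $c_j(w)$ be the automorphism sending $x_j$ to $w^{-1}x_jw$ and fixing the other generators. The map $w\mapsto c_j(w)$ is a homomorphism.

### The group $\mathrm{Out}(W_4)$

Let $x_1,\dots,x_4$ be the standard involutions. Let $\sigma_i$ be the Artin automorphism $x_i\mapsto x_ix_{i+1}x_i$, $x_{i+1}\mapsto x_i$. These define a faithful action of the braid group $B_4$ on $W_4$, by Birman–Hilden (see [CP]).

Every braid fixes $x_1x_2x_3x_4$. This element generates its own centralizer, and conjugation by it is the full twist. So $B_4/Z(B_4)$ embeds in $\mathrm{Out}(W_4)$.

Put $\Delta=(\sigma_1\sigma_2)^3$ and $\Delta'=(\sigma_2\sigma_3)^3$, and consider the cyclic sequence
$$\sigma_1,\ \Delta,\ \sigma_2,\ \Delta',\ \sigma_3.$$
View $B_4/Z(B_4)$ inside the mapping class group of the five-punctured sphere. These elements are twists or half-twists about the round curves enclosing the punctures $12$, $123$, $23$, $234$ and $34$. Consecutive curves are disjoint and distinct, and nonconsecutive curves intersect essentially. So the hypotheses of Lemma 5.1 hold.

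Rescale so that $|\sigma_1|=1$, and put $\chi=\langle\sigma_1,\cdot\rangle$. Let $y=x_1x_2$, and let $\tau$ interchange $x_3$ and $x_4$. The elements $\tau$, $c_3(y)$, $c_4(y)$ and $c_4(x_3)$ all commute with $\sigma_1$.

The automorphism $\sigma_1^2$ conjugates $x_1,x_2$ by $y$, and $\Delta$ conjugates $x_1,x_2,x_3$ by $yx_3$. So in $\mathrm{Out}(W_4)$ we have
$$\sigma_1^2=c_3(y)c_4(y),\qquad\Delta=c_4(y)c_4(x_3),\qquad\sigma_3=c_4(x_3)\tau.$$
The homomorphism $\chi$ kills the involutions $\tau$ and $c_4(x_3)$. It takes equal values on $c_3(y)$ and $c_4(y)$, which are conjugate by $\tau$. Therefore
$$\langle\sigma_1,\sigma_3\rangle=0,\qquad\langle\sigma_1,\Delta\rangle=\chi(c_4(y))=1.$$

The elements $\sigma_1$ and $\sigma_2$ are conjugate within $C(\Delta)$. Hence $\langle\Delta,\Delta\rangle=6\langle\Delta,\sigma_1\rangle=6$, and
$$\angle(\sigma_1,\Delta)=\arccos(1/\sqrt6)<3\pi/8.$$
The inequality holds because $\cos^2(3\pi/8)=(2-\sqrt2)/4<1/6$.

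The pairs $(\sigma_2,\Delta)$, $(\sigma_2,\Delta')$ and $(\sigma_3,\Delta')$ are all conjugate to $(\sigma_1,\Delta)$. So the five angles sum to less than $\pi/2+4\cdot3\pi/8=2\pi$. This contradicts Lemma 5.1.

### The groups $P\Sigma\mathrm{Aut}_3$ and $P\Sigma\mathrm{Out}_4$

The first group embeds in the second by fixing $x_4$, so one computation handles both.

Let $F=\langle x_2,x_3\rangle$. The subgroup $c_1(F)$ and the group of inner automorphisms of $F_3$ by elements of $F$ generate a direct product $F\times F$. Put $a=c_1(x_2)$, and let $z$ be the inner automorphism $x\mapsto x_2^{-1}xx_2$. Let $a'$ and $z'$ be their conjugates by $x_3$ within their respective factors of $F\times F$.

The cycle $a,z,a',z'$ satisfies the hypotheses of Lemma 5.1. Its four angles are equal, by conjugacy. So each is at least $\pi/2$, which means $\langle z,c_1(x_2)\rangle\le0$. Interchanging the roles of $x_1$ and $x_3$ gives $\langle z,c_3(x_2)\rangle\le0$.

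But $z=c_1(x_2)c_3(x_2)$. Hence $|z|^2=\langle z,z\rangle\le0$, a contradiction. This proves Theorem C. ∎
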